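\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{df}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\renewcommand{\phi}{\varphi}
\newcommand{\ep}{\varepsilon}
\newcommand{\Cu}{\operatorname{Cu}}
\newcommand{\her}{\operatorname{her}}
\newcommand{\id}{\operatorname{id}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\BF}{B_{\mathcal{F}}}

\title{Pureness of crossed products and exactness of groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

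\begin{abstract}
We prove that the reduced crossed product of
a separable exact $\cZ$-stable $C^*$-algebra
by an arbitrary action of a countable exact group is pure.
Nothing is assumed about ideals, traces, outerness or amenability.
Conversely, every countable non-exact group acts on
a unital separable nuclear $\cZ$-stable $C^*$-algebra
in such a way that the reduced crossed product fails strict comparison.
Thus this permanence property characterizes exactness of the group.
\end{abstract}

\section{Introduction}

Tensorial absorption of the Jiang-Su algebra $\cZ$ \cite{JS} is
the regularity condition on which
the classification of simple nuclear $C^*$-algebras rests.
Its counterpart at the level of the Cuntz semigroup is pureness.
Following W. Winter \cite{W}, a $C^*$-algebra is called pure
if its Cuntz semigroup is almost unperforated and almost divisible.
Every $\cZ$-stable $C^*$-algebra is pure \cite{R,APTV}.
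Outside the nuclear setting pureness is the more common property.
For instance, $C^*_r(\mathbb F_2)$ is pure \cite{AGKP,APTV}
although it is not $\cZ$-stable.

A basic question is whether regularity survives
the passage to a crossed product.
I. Hirshberg and W. Winter \cite{HW} obtained permanence of $\cZ$-stability
under a Rohlin property.
H. Matui and Y. Sato \cite{MS} obtained it
for strongly outer actions of $\Z^N$ and of finite groups
on a class of simple algebras with finitely many extremal traces,
by showing that such actions absorb the trivial action on $\cZ$.
Their hypotheses were relaxed in \cite{Sa,Sz,GHV,Wo}.
A recent preprint of OpenAI \cite{OAI} treats all actions of amenable groups
on unital simple nuclear stably finite $\cZ$-stable algebras,
and E. Gardella \cite{Ga} treats all amenable actions
on unital simple nuclear $\cZ$-stable algebras.
These theorems fail without some amenability.
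The crossed product of the Bernoulli shift of $\mathbb F_2$
on $\cZ^{\otimes\mathbb F_2}$ generates a II$_1$-factor without property $\Gamma$,
and so it is not $\cZ$-stable.
For general groups one therefore asks for pureness,
a question raised by C. Schafhauser, A. Tikuisis and S. White \cite{STW}.
The positive answers in the literature use
special features of the group or of the action,
such as Rohlin type conditions \cite{ABMPS},
tracial amenability together with paradoxical towers \cite{GGKNV},
or almost periodicity \cite{Oh,To}. See also \cite{Be}.

In this paper we determine the groups for which permanence always holds
(Theorems \ref{main} and \ref{nonexact}):
\emph{a countable discrete group $G$ is exact if and only if
$A\rtimes_rG$ is pure for every action of $G$
on every separable exact $\cZ$-stable $C^*$-algebra $A$.}
Neither $A$ nor the crossed product is assumed to be simple or unital.
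This is the main point of the theorem.
The ideals of $A\rtimes_rG$ need not come from $A$,
and the action may be inner on some subquotients and outer on others.
A positive element of the crossed product
then need not dominate any non-zero element of $A$,
so the usual way of absorbing tracially small errors is not available.

The proof of pureness has three ingredients.
The first is a recurrence type theorem (Theorem \ref{recurrence}).
A central sequence $w$ of $A$ does not commute with the group,
so $w^*aw$ is only a twisted version of an element $a\in A\rtimes_rG$.
We show that $a$ can be recovered from
boundedly many independent twistings, whatever they are.
The argument adapts to fields of subgroups
R. J. Zimmer's theorem on the range of a cocycle of an amenable action \cite{Z},
together with the convexity argument of C. Anantharaman-Delaroche \cite{AD}.
The second ingredient is a construction of central sequences
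whose translates form a free semicircular family
under all extremal traces at once (Lemma \ref{gauss}).
It yields comparison outside a small central element (Proposition \ref{modsmall}).
The use of free circular sums for comparison goes back to
U. Haagerup and S. Thorbj{\o}rnsen \cite{H,HT},
and the suppression of crossing pairings is modelled on
the intrinsic freeness of \cite{BBvH}.
Gaussian variables attached to commuting central copies
also occur, in a different way, in \cite{OAI,Ga}.
The third ingredient is an induction in the Cuntz semigroup
which uses recurrence to assemble these partial comparisons
(Theorem \ref{comparison}).
In the last section we prove the converse by combining
the ghost operators of J. Roe and R. Willett \cite{RW}
with an Euler class obstruction of J. Villadsen's type \cite{Vi}.

\section{Preliminaries}

Throughout, $G$ is a countable discrete group with neutral element $1$,
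and all actions of $G$ are written $\alpha$.
The canonical unitaries of a reduced crossed product are $\lambda_g$.
The minimal and algebraic tensor products are $\otimes$ and $\odot$.
The set of tracial states of $E$ is $T(E)$,
and a supremum over the empty set is zero.
Inequalities involving scalars are read in the unitization.
We fix a free ultrafilter $\omega$ on $\N$
and write $E_\omega$ and $\prod_\omega E_n$ for norm ultrapowers and ultraproducts.
The phrase ``for most $n$'' refers to $\omega$.

We write $\precsim$ for Cuntz subequivalence,
$[a]$ for the class of $a$ in the Cuntz semigroup $\Cu(E)$,
$\ll$ for compact containment,
and $\her(a)$ for $\overline{aEa}$.
The following standard facts are used without comment (see \cite{APT}).
\begin{itemize}
\item If $a,b\geq0$ and $a\leq\ep+b$, then $(a-\ep)_+\precsim b$.
Also $[a+b]\leq[a]+[b]$.
\item If $a\precsim b$ and $\ep>0$, then there are $\theta>0$ and $x$ with
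$x^*x=(a-\ep)_+$ and $xx^*\in\her((b-\theta)_+)$.
\item If $(a_n)\precsim(b_n)$ in $E_\omega$ and $\ep>0$,
then there is $\theta>0$ with $(a_n-\ep)_+\precsim(b_n-\theta)_+$ for most $n$.
Conversely, the latter relation implies $((a_n)-\ep)_+\precsim(b_n)$.
\end{itemize}
We also use the following property of $\Cu(E)$ \cite[Chapter 4]{APT}.
\begin{itemize}
\item[(O5)] If $x+y\leq z$, $x'\ll x$ and $y'\ll y$, then
there is $c$ with $x'+c\leq z\leq x+c$ and $y'\leq c$.
\end{itemize}

\begin{lem}\label{split}
If $x'\ll x$ and $(M+1)x\leq y$ in $\Cu(E)$, then
there is $c$ with $x'+c\leq y$ and $My\leq(M+1)c$.
\end{lem}
\begin{proof}
Choose $x'\ll x''\ll x$ and apply (O5) to $x''+Mx\leq y$.
We get $c$ with $x'+c\leq y\leq x''+c$ and $Mx''\leq c$.
\end{proof}

\begin{df}
We write $x<_sy$ if $(k+1)x\leq ky$ for some $k\in\N$.
A $C^*$-algebra has $m$-comparison if, in its Cuntz semigroup,
$x<_sy_j$ for $j=0,\dots,m$ implies $x\leq y_0+\dots+y_m$.
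It is $n$-almost divisible if for all $x'\ll x$ and $N\in\N$
there is $y$ with $Ny\leq x$ and $x'\leq(N+1)(n+1)y$.
It is pure if both conditions hold with $m=n=0$.
The case $m=0$ of the first condition is almost unperforation,
also called strict comparison.
\end{df}

\begin{thm}[{\cite{APTV}}]\label{mnpure}
A $C^*$-algebra which has $m$-comparison and is $n$-almost divisible
for some $m$ and $n$ is pure.
\end{thm}

Suppose that $G$ is exact.
Then the following hold (see \cite{KW,Oz1} and \cite[Chapters 4, 5]{BO}).
\begin{itemize}
\item[(E1)] For an invariant ideal $I\subset E$,
the kernel of $E\rtimes_rG\to(E/I)\rtimes_rG$ is $I\rtimes_rG$.
If $E$ is exact, then so is $E\rtimes_rG$.
\item[(E2)] $G$ acts amenably on a compact metrizable space $X$.
That is, there are finitely supported maps $\mu_i:G\to C(X)_+$ with
$\sum_t\mu_i(t)=1$ and
$\lVert\sum_t\lvert\alpha_g(\mu_i(t))-\mu_i(gt)\rvert\rVert\to0$ for all $g$.
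If $C(X)$ maps unitally and equivariantly into the center of $M(E)$,
then the full and reduced crossed products of $E$ agree.
\item[(E3)] For $G$-algebras $E_n$ there is a canonical homomorphism
$(\prod_\omega E_n)\rtimes_rG\to\prod_\omega(E_n\rtimes_rG)$.
This is (E1) applied to the quotient map $\prod E_n\to\prod_\omega E_n$.
\end{itemize}

From here until Theorem \ref{comparison} we assume that
\emph{$G$ is exact and acts on
a separable, stable, exact and $\cZ$-stable $C^*$-algebra $A$}.
Put $B=A\rtimes_rG$.
Let $\cF$ be the quotient of $A_\omega\cap A'$ by the annihilator of $A$.
This is a unital $G$-algebra,
and multiplication defines an equivariant homomorphism
$A\otimes_{\max}\cF\to A_\omega$ \cite{Ki}.
Set
\[
\BF=(A\otimes_{\max}\cF)\rtimes_rG.
\]
By (E3) we have a homomorphism $\BF\to B_\omega$ which is the identity on $B$.
Since $A$ is stable, every class in the Cuntz semigroup of
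$B$, $\BF$ or $B_\omega$ is represented in the algebra itself.

A \emph{block} is a separable unital $G$-invariant $C^*$-subalgebra of $\cF$.
As $A$ is $\cZ$-stable, the commutant in $\cF$ of any separable set
contains a unital copy of $\cZ$ \cite{Ki}.
Hence, for any block $D$, the $G$-invariant algebra $\cF\cap D'$ contains
any number of mutually commuting blocks, each containing a unital copy of $\cZ$.
For the same reason $\Cu(\cF\cap D')$ is almost unperforated
by \cite[Theorem 4.5]{R}.

We close this section with a form of Voiculescu's inequality \cite{Vo}.

\begin{lem}\label{free}
Let $(\Gamma_t)_t$ be a finite free family of von Neumann subalgebras
of a tracial von Neumann algebra $(\Gamma,\tau)$.
Let $H$ be a Hilbert space and put $\Psi=\id\otimes\tau$.
Suppose that $m_t\in B(H)\bar\otimes\Gamma_t$ satisfy
$\Psi(m_t)=0$ and $\lVert m_t\rVert\leq\ep$.
Then $\sum m_t=V+R$ on $H\otimes L^2(\Gamma)$, where
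\[
\Bigl\lVert V^*V-\sum\Psi(m_t^*m_t)\Bigr\rVert\leq\ep^2,\qquad
\lVert R\rVert\leq\Bigl\lVert\sum\Psi(m_tm_t^*)\Bigr\rVert^{1/2}+\ep,
\]
and $V^*V\leq\sum\Psi(m_t^*m_t)$.
\end{lem}
\begin{proof}
We may assume that the $\Gamma_t$ generate $\Gamma$.
Let $E_t$ be the projection onto the span of the reduced words
which begin with a letter from $\Gamma_t$.
These projections are mutually orthogonal, and
$(1-E_t)w(1-E_t)=\Psi(w)(1-E_t)$ for $w\in B(H)\bar\otimes\Gamma_t$.
Put $V=\sum m_t(1-E_t)$.
The $t$-th summand has range under $E_t$, so
$V^*V=\sum\Psi(m_t^*m_t)(1-E_t)$.
The remainder is $R=\sum E_tm_tE_t+(\sum m_t^*(1-E_t))^*$,
and its second term is estimated in the same way as $V$.
\end{proof}

\section{A recurrence type theorem}

The aim of this section is Theorem \ref{recurrence}.
We first treat a universal commutative model of twisting.

Let $\Omega$ be the compact metrizable space of positive definite kernels
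$\kappa:G\times G\to\mathbb C$ with $\kappa(s,s)=1$.
Write $\kappa_{s,t}\in C(\Omega)$ for the coordinate functions,
and let $G$ act by $\alpha_g(\kappa_{s,t})=\kappa_{gs,gt}$.
Fix numbers $p_k>0$ $(k\in G)$ with $\sum p_k=1$ and $\sum\sqrt{p_k}<\infty$.
Let $q_n$ $(n\geq1)$ be proportional to $1/n!$ with $\sum q_n=1$.
Set
\[
\phi(g)=\sum_{k\in G}p_k\kappa_{k,gk}\in C(\Omega),\qquad
B_\Omega=(A\otimes C(\Omega))\rtimes_rG.
\]
A map $m$ from $G$ to a unital commutative $G$-algebra $C$
will be called positive definite if
$m(1)=1$ and the kernel $(s,t)\mapsto\alpha_s(m(s^{-1}t))$ is positive definite.
In that case $\sum x_g\lambda_g\mapsto\sum m(g)x_g\lambda_g$ extends to
a completely positive contraction of $(A\otimes C)\rtimes_rG$,
because it is a Schur multiplier in the regular representation.
The map $\phi$ is positive definite.
We let $\Phi$ be the associated map on $B_\Omega$ and put
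\[
\eta=\sum_{n\geq1}q_n\Phi^n.
\]

If $\kappa(s,t)$ is the Gram matrix of unit vectors $\xi_s$, then
$\phi(g)(\kappa)=1$ exactly when $\xi_{gk}=\xi_k$ for all $k$.
Hence, for $H_\kappa=\{g\mid\phi(g)(\kappa)=1\}$,
\begin{equation}\label{subgroups}
H_\kappa\text{ is a subgroup fixing }\kappa,\quad\text{and}\quad
H_{g\kappa}=gH_\kappa g^{-1}.
\end{equation}
Let $z_g$ be the characteristic function of $\{\kappa\mid g\in H_\kappa\}$.
We use the same symbol for its image in the bidual or in a representation.

\begin{lem}\label{day}
Let $\cM$ be a commutative von Neumann algebra with separable predual
on which $G$ acts, and let $C(\Omega\times X)\to\cM$ be
an equivariant unital homomorphism, with $X$ as in (E2).
Then the constant function $1$ is a pointwise strong limit of
a sequence of positive definite maps $m:G\to\cM$ of the form
\[
m(g)=\sum_{k\in T}f_kz_{gk^{-1}}\qquad(T\subset G\text{ finite},\ f_k\in\cM).
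\]
\end{lem}
\begin{proof}
Let $\cM_0=\{f\in\cM\mid\alpha_g(f)z_g=fz_g\text{ for all }g\}$.
By \eqref{subgroups} this is an invariant von Neumann subalgebra
containing every $z_g$.
Write $\cM_0=L^\infty(Y,\mu)$, where $G$ acts non-singularly
on the standard probability space $(Y,\mu)$.
For almost all $y$, the set $H_y=\{g\mid z_g(y)=1\}$ is a subgroup fixing $y$,
and $H_{gy}=gH_yg^{-1}$.
For $\nu:G\to\cM$ put $(g\nu)(t)=\alpha_g(\nu(g^{-1}t))$.
On the real space $L^1(Y\times G)$ consider the seminorm
\[
\lVert\nu\rVert_H=\int_Y\sum_{q\in H_y\backslash G}\lvert\nu_y(q)\rvert\,d\mu(y),
\qquad\nu_y(q)=\sum_{t\in q}\nu(t)(y).
\]
Let $\mathcal V$ be the convex set of finitely supported maps
$\nu:G\to(\cM_0)_+$ with $\sum_t\nu(t)=1$.
We claim that for every finite $K\subset G$,
\begin{equation}\label{reiter}
\inf_{\nu\in\mathcal V}\sum_{g\in K}\lVert g\nu-\nu\rVert_H=0.
\end{equation}

Suppose that the infimum is $c>0$.
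The Hahn-Banach theorem gives self-adjoint $u_g\in\ell^\infty(G,\cM_0)$, $g\in K$,
which are bounded for $\lVert\cdot\rVert_H$ as functionals and satisfy
$\sum_g\langle u_g,g\nu-\nu\rangle\geq c$ on $\mathcal V$.
The boundedness forces $z_hu_g(ht)=z_hu_g(t)$,
and so $z_h(hu_g)=z_hu_g$ for all $h\in G$.
Define $J_g\in L^1(Y)$ by $\int\alpha_g(f)\,d\mu=\int J_gf\,d\mu$, and put
\[
U(t)=\sum_{g\in K}\bigl(J_g\cdot(g^{-1}u_g)(t)-u_g(t)\bigr).
\]
Then $\langle U,\nu\rangle\geq c$ on $\mathcal V$,
which means that $\int\inf_tU(t)\,d\mu\geq c$.

Let $P(u)$ be the weak$^*$ limit along $\omega$ of $\sum_t\mu_i(t)u(t)$.
The map $P:\ell^\infty(G,\cM)\to\cM$ is
positive, unital, $\cM$-linear and equivariant.
From $z_h(hu_g)=z_hu_g$ we obtain $P(u_g)\in\cM_0$.
Applying $P$ over each of the sets $\{\max_gJ_g\leq n\}$ gives
\[
\sum_{g\in K}\bigl(J_g\alpha_g^{-1}(P(u_g))-P(u_g)\bigr)\geq\inf_tU(t).
\]
The left hand side has integral zero.
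This contradiction proves \eqref{reiter}.

For $\nu\in\mathcal V$ define
\[
m(g)(y)=\sum_{q\in H_y\backslash G}\bigl(\nu_y(q)\,(g\nu)_y(q)\bigr)^{1/2}.
\]
Then $\alpha_s(m(s^{-1}t))(y)$ is the inner product of
$(s\nu)_y^{1/2}$ and $(t\nu)_y^{1/2}$ in $\ell^2(H_y\backslash G)$.
So $m$ is positive definite, and
$\int(1-m(g))\,d\mu\leq\lVert g\nu-\nu\rVert_H$.
Since $H_y$ fixes $y$, the number $m(g)(y)$ depends only on the coset $H_yg$.
It vanishes unless this coset meets
$T=(\operatorname{supp}\nu)(\operatorname{supp}\nu)^{-1}$.
Thus $m$ has the required form, with
$f_k=m(k)/\sum_{k'\in T}z_{k'k^{-1}}$.
\end{proof}

\begin{prop}\label{hereditary}
Let $b\in(B_\Omega)_+$ and $h=\eta(b)$. Then $b\in\her(h)$, and
\[
\lim_{\ep\to0}\lVert b\,\eta(h(h+\ep)^{-1})\,b-b^2\rVert=0.
\]
\end{prop}
\begin{proof}
For $x\in B_\Omega$ let $E(x)$ be the strong limit of
$n^{-1}(\Phi(x)+\dots+\Phi^n(x))$ in $B_\Omega^{**}$.
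The limit exists for $x=x_g\lambda_g$, where it equals $z_gx_g\lambda_g$.
Hence it exists for all $x$, and $E$ is a completely positive contraction.
By \eqref{subgroups}, the elements $fz_gx\lambda_g$,
with $f$ a bounded Borel function on $\Omega$ and $x\in A$, span a $*$-algebra.
Its weak closure contains $E(B_\Omega)$
and is fixed pointwise by the normal extension of $\eta$.
In particular the kernel projection $e$ of $E(b)$ satisfies $\eta(e)=e$.

We claim that $be=0$.
Every cyclic representation of $B_\Omega$ is contained in the restriction of
a non-degenerate representation of $(A\otimes C(\Omega\times X))\rtimes_rG$
on a separable Hilbert space.
So it suffices to prove the claim in a representation of the latter kind.
Let $\cM$ be the weak closure of $C(\Omega\times X)$.
By (E2) the representation extends to $(A\otimes\cM)\rtimes_rG$.
Each $m$ from Lemma \ref{day} therefore defines a contraction $\Theta_m$
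from $B_\Omega$ to the bounded operators, and
\[
\Theta_m(x)=\sum_{k\in T}f_k\lambda_kE(\lambda_k^*x).
\]
Indeed, both sides are continuous in $x$, and for $x=x_g\lambda_g$
both are equal to $m(g)x_g\lambda_g$.
Take $x=b^{1/2}$.
The Schwarz inequality gives
$E(\lambda_k^*x)^*E(\lambda_k^*x)\leq E(b)$, and so $\Theta_m(x)e=0$.
As $m$ runs through the sequence of Lemma \ref{day},
$\Theta_m(x)$ converges strongly to $x$.
Hence $xe=0$, as claimed.

Let $e'$ be the kernel projection of $h$.
Then $\Phi^n(b)e'=0$ for all $n\geq1$, and so $e'\leq e$.
Thus $be'=0$, which says that $b\in\her(h)$.
Moreover $\eta(e')\leq e$.
Therefore $b^2-b\eta(h(h+\ep)^{-1})b$ decreases strongly to $b\eta(e')b=0$,
and the convergence is in norm by Dini's theorem.
\end{proof}

A \emph{column} in a block $D$ is
a finite family $(w_l)_l$ in $D$ with $\sum_lw_l^*w_l=1$.
Suppose that $(w_{j,l})_l$ is a column in $D_j$ for $j=1,\dots,N$,
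where the blocks $D_j$ commute with each other.
For a finite set $K\subset G$, a \emph{$K$-word} is a product
\[
w=\prod_{j\in S}\alpha_{k_j}(w_{j,l_j}),\qquad
\emptyset\neq S\subset\{1,\dots,N\},\quad k_j\in K.
\]
Sums over $K$-words run over all choices of $S$, $(k_j)$ and $(l_j)$.

\begin{thm}\label{recurrence}
For any $a\in B_+$ and $\ep>0$ there are $N\in\N$, $C>0$
and a finite set $K\subset G$ with the following property.
For arbitrary columns in any $N$ mutually commuting blocks,
\[
a\leq\ep+C\sum_ww^*aw\quad\text{in }\BF,
\]
where $w$ runs over the $K$-words.
\end{thm}
\begin{proof}
Since $a\in\her(\eta(a))$, we have $a\leq\ep/4+C\eta(a)$ for some $C$.
Let $\Phi_K$ be the multiplier by $\sum_{k\in K}p_k\kappa_{k,gk}$.
For $K$ and $n_0$ large enough,
\begin{equation}\label{universal}
a\leq\ep/2+C\sum_{n=1}^{n_0}q_n\Phi_K^n(a)\quad\text{in }B_\Omega.
\end{equation}
Suppose that, with these $C$ and $K$, the assertion fails for every $N$.
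For each $N$ choose columns for which it fails, and put
\[
\kappa^{(N)}_{s,t}=\frac1N\sum_{j=1}^N\sum_l
\alpha_s(w_{j,l})^*\alpha_t(w_{j,l})\in\cF.
\]
This is a positive definite kernel with $1$ on the diagonal,
and any two of its values commute up to $2/N$.
So we obtain an equivariant unital homomorphism $C(\Omega)\to\cF_\omega$
and, by (E3), a homomorphism $B_\Omega\to(\BF)_\omega$.
For $x\in B$, the image of $\Phi_K^n(x)$ is represented by the sequence
\[
\frac{n!}{N^n}\sum_{w:\ \lvert S\rvert=n}\Bigl(\prod_{j\in S}p_{k_j}\Bigr)w^*xw.
\]
For $x=x_g\lambda_g$ this follows by expanding the $n$-th power,
since the terms with a repeated index $j$ contribute $O(n^2/N)$.
The general case follows because both sides are contractive in $x$.
All coefficients above are at most $1$.
Hence \eqref{universal} gives the desired inequality for most $N$,
a contradiction.
\end{proof}

In applications of the theorem we put
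$\tilde a=\sum_{k\in K}\lambda_k^*a\lambda_k$.
If $w=\alpha_k(z)w'$ with $k\in K$ and $z,w'\in\cF$, then for any $\delta>0$,
\begin{equation}\label{word}
w^*aw\leq\delta w'^*w'+w'^*\lambda_k(z^*\tilde az-\delta)_+\lambda_k^*w'.
\end{equation}

\section{Small elements generating a given ideal}

As a first use of recurrence, we show that
every element of $\Cu(B)$ dominates many copies of an element
which generates almost the same ideal (Proposition \ref{glimm}).
The next lemma provides twisted versions of such elements.
The cancellation in its proof is that of Lindsey's lemma on Hadamard matrices.

\begin{lem}\label{place}
Let $a,c\in(\BF)_+$, and suppose that $a$ lies in the closed ideal generated by $c$.
For any block $D$, $k\in\N$ and $\delta>0$,
there are a contraction $z$ and finitely many elements $y_l$ in $\cF\cap D'$
such that
\[
\sum_ly_l^*y_l=1,\qquad z^*zy_l=y_l,\qquad k[(z^*az-\delta)_+]\leq[c].
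\]
\end{lem}
\begin{proof}
Choose $w_1,\dots,w_d\in\BF$ with $\lVert a-\sum w_l^*cw_l\rVert<\delta/2$.
After enlarging $D$, we can approximate each $w_l^*cw_{l'}$ as closely as we like
by a sum $\sum_{g\in K}x_g\lambda_g$
with $x_g\in A\odot D$ and $K\ni1$ finite.
Fix these approximations, and let $N>kd$ be a large prime.

We first find a block $D_1\subset\cF\cap D'$,
elements $s_1,\dots,s_N\in D_1$ and a positive contraction $f\in D_1$
such that $f$ acts as a unit on a full positive element of $D_1$ and
\[
s_i^*s_i=f,\qquad s_i^*\alpha_g(s_j)=0\quad(i\neq j,\ g\in K).
\]
For the triples $(i,j,g)$ with $i\neq j$ and $g\in K$,
take mutually commuting blocks in $\cF\cap D'$, each with a unital copy of $\cZ$.
In the copy belonging to $(i,j,g)$ choose
orthogonal non-zero positive elements $e$ and $e'$.
Assign $e$ to $i$ and $\alpha_g^{-1}(e')$ to $j$.
Let $b_i$ be the product of all elements assigned to $i$.
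Then $b_i\alpha_g(b_j)=0$, and each $b_i$ is full,
say $\sum_{l=1}^Lt_{i,l}^*b_i^2t_{i,l}=1$.
Take one more copy of $\cZ$ in $\cF\cap D'$ commuting with all these elements.
An order zero map $M_L\to\cZ$ provides $v_1,\dots,v_L$ in it with
$v_l^*v_{l'}=\delta_{l,l'}f$, where $f$ is a positive contraction
acting as a unit on a non-zero positive element of this copy.
Then $s_i=\sum_lb_it_{i,l}v_l$ are as required.

Choose $s'_j$ and $f'$ in the same way,
in a block commuting with $D$ and $D_1$.
Let $\zeta$ be a primitive $N$-th root of unity and put
\[
z_q=\frac1N\sum_{i,j=1}^N\zeta^{qij}s_is'_j\qquad(q\in\Z/N\Z).
\]
For $g\in K$,
\[
z_q^*\alpha_g(z_{q'})=\frac1{N^2}\sum_{i,j}\zeta^{(q'-q)ij}\,
s_i^*\alpha_g(s_i)\,s_j'^*\alpha_g(s'_j).
\]
When $q=q'$ this does not depend on $q$, and in particular $z_q^*z_q=ff'$.
When $q\neq q'$ its norm is at most $N^{-1/2}$,
because the matrix $(\zeta^{(q'-q)ij})_{i,j}$ has norm $N^{1/2}$.
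Let $z=z_0$.
It follows that $z_q^*w_l^*cw_{l'}z_{q'}$ is as close as we like to
$\delta_{q,q'}z^*w_l^*cw_{l'}z$.
Choose distinct residues $q(p,l)$ for $p\leq k$ and $l\leq d$,
and let $W$ be the row with entries $\sum_lw_lz_{q(p,l)}$.
Then $\lVert W^*cW-1_k\otimes z^*az\rVert<\delta$,
which gives $k[(z^*az-\delta)_+]\leq[c]$.

Finally, $z^*z=ff'$ acts as a unit on
a full positive element $o$ of $\cF\cap D'$.
Write $1=\sum t_l^*ot_l$ and put $y_l=o^{1/2}t_l$.
\end{proof}

\begin{prop}\label{glimm}
For any $x'\ll x$ in $\Cu(B)$ and $k\in\N$,
there are $f\in\Cu(B)$ and $L\in\N$ with $kf\leq x$ and $x'\leq Lf$.
\end{prop}
\begin{proof}
Let $x=[a]$ and choose $\ep>0$ with $x'\leq[(a-4\ep)_+]$.
Take $N,C,K$ from Theorem \ref{recurrence},
and put $\delta=\ep/(C(1+\lvert K\rvert)^N)$.
Starting with $c_0=[a]$, we choose $z_j$, $y_{j,l}$ and $c_j\in\Cu(\BF)$
for $j=1,\dots,N$ so that
\[
k[(z_j^*\tilde az_j-\delta)_+]+c_j\leq c_{j-1}\leq2c_j.
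\]
At the $j$-th step we have $[a]\leq2^{j-1}c_{j-1}$.
So Lemma \ref{place} gives $z_j$ and $y_{j,l}$,
commuting with the blocks generated at the earlier steps, such that
$2k[(z_j^*\tilde az_j-\delta/2)_+]\leq c_{j-1}$.
Lemma \ref{split} with $M=1$ then gives $c_j$.
Put $f_0=\sum_j[(z_j^*\tilde az_j-\delta)_+]$, so that $kf_0\leq[a]$.

Apply Theorem \ref{recurrence} to the columns $(z_jy_{j,l})_l$.
Write each $K$-word as $w=\alpha_{k_j}(z_j)w'$ with $j=\min S$.
Then $\sum_ww'^*w'\leq(1+\lvert K\rvert)^N$.
By \eqref{word}, $a\leq2\ep+b$ for a positive element $b$
with $[b]\leq Lf_0$ for some $L$.
Hence $[(a-2\ep)_+]\leq Lf_0$.
Now map to $B_\omega$ and represent $f_0$ by a positive sequence $(e_n)$.
For some $\theta>0$ and most $n$,
the class $f=[(e_n-\theta)_+]$ has the required properties.
\end{proof}

\section{Free families of central sequences}

In this section we obtain comparison
outside a small invariant element of $\cF$ (Proposition \ref{modsmall}).
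For circular and semicircular families we refer to \cite{NS},
and for Wick's formula and hypercontractivity to \cite{Ja}.

\begin{lem}\label{gauss}
For any finite set $K\subset G$, $k\in\N$ and $\ep>0$,
there are a block $D$ and $Y_1,\dots,Y_k\in D$ with the following property.
For every extremal $\tau\in T(D)$ there is a real kernel $\kappa\in\Omega$
such that the $*$-moments of order at most $k$ of
$(\alpha_g(Y_i))_{g\in K,\,i\leq k}$ under $\tau$ are within $\ep$ of those of
a circular family $(s_{g,i})$ in which $s_{g,i}^*s_{h,j}$ has trace
$\delta_{i,j}\kappa(g,h)$.
\end{lem}
\begin{proof}
Fix unitaries $u,v\in\cZ$ which do not commute.
Let $0<t<1/2$ and $m\in\N$.
We will choose $t$ first and $m$ afterwards.
Take mutually commuting blocks $D_1,\dots,D_m$,
each with a unital copy of $\cZ$, and let $D$ be the block they generate.
Give the set $\Lambda=\{*\}\cup(K\times\{u,u^*,v,v^*\})$
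the probability measure which has mass $1-t$ at $*$ and is uniform elsewhere.
Put $u^{(j)}_*=1$ and $u^{(j)}_{(g,w)}=\alpha_g^{-1}(w)$,
with $w$ taken in the $j$-th copy of $\cZ$.
For $x\in\Lambda^m$ let $u_x=\prod_ju^{(j)}_{x_j}$,
and let $\mu_x$ be the mass of $x$ for the product measure.
Define
\[
Y_i=\sum_{x\in\Lambda^m}\sigma_{i,x}\sqrt{\mu_x}\,u_x,
\]
where the $\sigma_{i,x}$ are independent standard complex Gaussian variables.

An extremal trace $\tau$ of $D$ is
the product of its restrictions $\tau_j\in T(D_j)$.
Fix a word $W$ of length at most $k$ in the letters
$\alpha_g(Y_i)$ and $\alpha_g(Y_i)^*$ with $g\in K$.
Then $\tau(W)$ is a multilinear function $f(\tau_1,\dots,\tau_m)$.
The same formula defines $f$ on all of $\prod_jT(D_j)$,
which we may assume to be non-empty.
Below, the constants $C,\delta>0$ are independent of $m$ and of the traces.

By Wick's formula, $\E f=\sum_\pi\prod_jI_j(\pi)$.
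Here $\pi$ runs over the pairings of the letters of $W$ which match
each translate of $Y_i$ with a translate of $Y_i^*$.
The number $I_j(\pi)$ is the mean of $\tau_j(W_j)$,
where $W_j$ is obtained by giving each pair an independent random $x\in\Lambda$
and substituting $u^{(j)}_x$ for $Y_i$ in the two letters of the pair.

Suppose that two pairs of $\pi$ cross, and give the value $*$ to all other pairs.
For suitable values of the two remaining variables, $W_j$ becomes each of
\[
1,\qquad uu',\qquad vv',\qquad uvu'v',
\]
with certain unitaries $u'$ and $v'$.
In the $2$-norm of $\tau_j$ we have
\[
\lVert uvu^*v^*-1\rVert_2\leq
\lVert uu'-1\rVert_2+\lVert vv'-1\rVert_2+\lVert uvu'v'-1\rVert_2.
\]
The left hand side is a positive constant $\beta$,
since $\cZ$ has a unique trace, which is faithful.
So $I_j(\pi)$ is an average of points of the unit disc in which both $1$ and
a point with real part at most $1-\beta^2/18$ have weight bounded below.
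Hence $\lvert I_j(\pi)\rvert\leq1-\delta$,
and $\pi$ contributes at most $(1-\delta)^m$.

To treat non-crossing pairings, put
\[
\psi(g,h)=\sum_x\mu_x\alpha_g(u_x)^*\alpha_h(u_x),\qquad
\kappa(g,h)=\tau(\psi(g,h)).
\]
The distribution of $u_x$ is invariant under the adjoint.
So $\psi(g,h)$ is also the mean of $\alpha_g(u_x)\alpha_h(u_x)^*$,
and $\kappa\in\Omega$ is real.
We have $\psi(g,h)=\prod_j\psi_j$ with $\psi_j=1-t+t\theta_j$
for contractions $\theta_j\in D_j$.
Set $s_j=1-\lVert\psi_j\rVert_2^2$ and
$V_j=\lVert\psi_j-\tau_j(\psi_j)\rVert_2^2$.
Then $s_j\geq t(1-t)\lVert1-\theta_j\rVert_2^2$ and
$V_j\leq t^2\lVert1-\theta_j\rVert_2^2$, so that $V_j\leq2ts_j$.
Therefore
\begin{align*}
\lVert\psi(g,h)-\kappa(g,h)\rVert_2^2
&=\prod_j(1-s_j)-\prod_j(1-s_j-V_j)\\
&\leq2t\sum_js_j\prod_{l<j}(1-s_l)\leq2t.
\end{align*}
A non-crossing pairing has a pair of adjacent letters.
Averaging over its variable produces some $\psi(g,h)$,
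which we replace by the scalar $\kappa(g,h)$.
Repeating this, we find that $\prod_jI_j(\pi)$ is within $k\sqrt{2t}$ of
the product of the numbers $\kappa(g,h)$ over the pairs.
Consequently, if $t$ is small and $m$ is large,
then $\E f$ is within $\ep/2$ of the circular moment, uniformly in the traces.

It remains to show that $f^\circ=f-\E f$ is uniformly small.
By Wick's formula, $\E\lvert f^\circ\rvert^2$ is a sum over those pairings of
the letters of two copies of $W$ which connect the two copies.
Each term is a product over $j$ of means of
$\tau_j(W_j)\overline{\tau_j(W'_j)}$.
Give the value $*$ to all pairs except for a connecting one,
and choose the value of that pair so that $W_j=u$.
As $u$ is not a scalar, we see that each mean has modulus at most $1-\delta$.
Hence $\E\lvert f^\circ\rvert^2\leq C(1-\delta)^m$.
Since $f^\circ$ is a Gaussian polynomial of degree at most $k$,
hypercontractivity gives
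\[
(\E\lvert f^\circ\rvert^q)^{1/q}\leq Cq^{k/2}(1-\delta)^{m/2}\qquad(q\geq2).
\]
The function $f^\circ$ depends on $\tau_j$ only through its restriction to
a subspace of $D_j$ whose dimension is at most a number $d$ independent of $m$.
On the span of these restrictions, consider the norm
whose unit ball is their absolutely convex hull.
Choose a maximal $1/(2m)$-separated set $T_j$ of restrictions.
It has at most $(1+4m)^{2d}$ elements.
By multilinearity, replacing one variable by a nearest point of $T_j$
changes $f^\circ$ by at most $(2m)^{-1}\sup\lvert f^\circ\rvert$.
So $\sup\lvert f^\circ\rvert$ is at most twice
the maximum of $\lvert f^\circ\rvert$ on $\prod_jT_j$.
Taking $q=m^2$, we obtain
\[
\E\sup\lvert f^\circ\rvert\leq2C(1+4m)^{2d/m}m^k(1-\delta)^{m/2}\to0
\quad(m\to\infty).
\]
There are finitely many words $W$, and so for large $m$
some value of $(\sigma_{i,x})$ has the required property.
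\end{proof}

Apply the lemma with $k=m$, $\ep=1/m$ and finite sets $K$ increasing to $G$.
Denote the resulting blocks by $D^{(m)}$ and put $\cD=\prod_\omega D^{(m)}$.
Let $\cT$ be the set of limits along $\omega$ of extremal traces of the $D^{(m)}$,
and let $J=\{x\in\cD\mid\tau(x^*x)=0\text{ for all }\tau\in\cT\}$.
This is a $G$-invariant ideal, possibly equal to $\cD$.

Let $c_i\in\cD$ be obtained by applying
the function $\max\{-3,\min\{s,3\}\}$ to $(Y_i+Y_i^*)/\sqrt2$ in each $D^{(m)}$
with $m\geq i$.
The moments of $(Y_i+Y_i^*)/\sqrt2$ converge uniformly to those of
the semicircle law on $[-2,2]$.
So the error caused by the truncation tends to zero
in $L^p$ for every $p<\infty$, uniformly over the extremal traces.
Hence, for each $\tau\in\cT$,
\begin{equation}\label{semicircular}
(\alpha_g(c_i))_{g\in G,\,i\in\N}\text{ is semicircular with covariance }
\delta_{i,j}\kappa_\tau(g,h)
\end{equation}
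for some real kernel $\kappa_\tau\in\Omega$.
In particular, the $G$-invariant algebras generated by the different $c_i$ are free.

\begin{lem}\label{quotient}
If $a,c\in B_+$ and $2n[a]\leq n[c]$ for some $n$,
then $a\precsim c$ in $(A\otimes(\cD/J))\rtimes_rG$.
\end{lem}
\begin{proof}
We may assume $J\neq\cD$.
Let $\Gamma\subset\cD/J$ be the unital $G$-algebra generated by the $c_i$.
The GNS representations of the traces $\tau|\Gamma$, $\tau\in\cT$,
form a faithful family.
By \eqref{semicircular} and Lemma \ref{free}, the averages
$l^{-1}\sum_{i\leq l}\alpha_s(c_i)\alpha_t(c_i)$ converge in norm to an element
which is the scalar $\kappa_\tau(s,t)$ in the representation of each $\tau$.
This gives an equivariant unital homomorphism
from $C(\Omega)$ to the center of $\Gamma$.
So $B_\Omega$ maps to $(A\otimes\Gamma)\rtimes_rG$,
and we omit this map from the notation.

For $\tau\in\cT$, represent $(A\otimes\Gamma)\rtimes_rG$ regularly on
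$H\otimes L^2(\Gamma,\tau)$, where $H=\ell^2(G)\otimes H_A$
and $A$ acts faithfully on $H_A$.
These representations form a faithful family.
In each of them $B_\Omega$ acts on $H$ alone.
Let $\Psi=\id\otimes\tau$.
Consider an element of the form
\[
d=\sum_{l\geq1}\ \sum_{k_1,\dots,k_l\in G}(q_lp_{k_1}\cdots p_{k_l})^{1/2}\,
\alpha_{k_1}(c_{i_1})\cdots\alpha_{k_l}(c_{i_l}),
\]
where the indices $i_\nu$ depend on $(k_1,\dots,k_l)$
and no index is used twice in the whole sum.
The series converges absolutely by the choice of $p_k$ and $q_l$.
By \eqref{semicircular}, the translates of $d$ have trace zero, and
both $\alpha_s(d)^*\alpha_t(d)$ and $\alpha_s(d)\alpha_t(d)^*$ have trace
$\sum_lq_l(\sum_kp_k\kappa_\tau(sk,tk))^l$. Thus
\begin{equation}\label{covariance}
\Psi(d)=0,\qquad\Psi(d^*xd)=\Psi(dxd^*)=\eta(x)\quad(x\in B_\Omega).
\end{equation}
Using disjoint sets of indices, we get as many such elements as we like,
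with a common norm bound, which generate free $G$-invariant subalgebras.

Fix $\delta>0$ and put $a_1=g(a)$, where $g$ is continuous, $0\leq g\leq1$,
$g=0$ on $[0,\delta/2]$ and $g=1$ on $[\delta,\infty)$.
From $2n[a]\leq n[c]$ we obtain a positive contraction $b\in\her(c)$
and an $n\times2n$ matrix $Z$ over $B$ with
$Z^*Z=1_{2n}\otimes a_1$ and $(1_n\otimes b)Z=Z$.
Let $x_i$ be the entries of $Z/\sqrt{2n}$. Then
\[
\sum_ix_i^*x_i=a_1,\qquad\sum_ix_ix_i^*\leq b/2,\qquad bx_i=x_i.
\]
Put $h=\eta(b)$ and $P=(h+\ep)^{-1/2}$.
For $t=1,\dots,l$, take elements $d_{i,t}$ and $d'_{i,t}$ as above,
all with disjoint sets of indices, and set
\[
m_{i,t}=l^{-1/2}\,b^{1/2}d_{i,t}P(d'_{i,t})^*x_i,\qquad Y=\sum_{i,t}m_{i,t}.
\]
By freeness and \eqref{covariance} we have $\Psi(m_{i,t})=0$ and
\begin{align*}
\sum\Psi(m_{i,t}^*m_{i,t})&=\sum_ix_i^*\eta(PhP)x_i,\\
\sum\Psi(m_{i,t}m_{i,t}^*)
&=b^{1/2}\eta\Bigl(P\eta\Bigl(\sum_ix_ix_i^*\Bigr)P\Bigr)b^{1/2}\leq\frac12.
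\end{align*}
By Proposition \ref{hereditary},
the first sum tends to $a_1$ in $B_\Omega$ as $\ep\to0$.
Choose $\ep$ small and then $l$ large.
Since $2^{-1/2}<3/4$, Lemma \ref{free} gives
\[
\lVert a_1^{1/2}\xi\rVert\leq\lVert Y\xi\rVert+\tfrac34\lVert\xi\rVert
\]
for all vectors $\xi$ in all of our representations.
Hence $a_1\leq4Y^*Y+3/4$, and so
$(a-\delta)_+\precsim(a_1-3/4)_+\precsim Y^*Y\precsim b\precsim c$.
\end{proof}

To return from the quotient we need the following averaging lemma
(compare \cite{Oz2}).

\begin{lem}\label{dixmier}
Let $D$ be a unital $C^*$-algebra and let $r\in(A\otimes_{\max}D)_+$.
If $\gamma>\sup_{\tau\in T(D)}\lVert(\id\otimes\tau)(r)\rVert$,
then there are finitely many $x_l\in D$ with
\[
\sum x_l^*x_l=1,\qquad\sum x_lx_l^*\leq2,\qquad
\Bigl\lVert\sum x_lrx_l^*\Bigr\rVert<\gamma.
\]
\end{lem}
\begin{proof}
The sums $\sum x_lrx_l^*$, subject to the first two conditions, form a convex set.
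If the assertion fails, then some state $\psi$ is at least $\gamma$ on this set.
In the GNS representation of $\psi$,
the von Neumann algebra $\cM$ generated by $D$ commutes with $A$.
Let $T$ be the center-valued trace on the finite part of $\cM$,
extended by zero on the properly infinite part.
Then $T$ is a pointwise weak limit of convex combinations of
maps $x\mapsto vxv^*$ with $v\in\cM$ an isometry.
On the finite part this is Dixmier's theorem,
and on the other part one uses isometries with mutually orthogonal ranges.
Each character of the center, composed with $T$,
is zero or a tracial state on $D$. So
\[
\Bigl\lVert\sum a_jT(d_j)\Bigr\rVert
\leq\sup_{\tau\in T(D)}\Bigl\lVert\sum a_j\tau(d_j)\Bigr\rVert
\qquad(a_j\in A,\ d_j\in D).
\]
Approximating $r$ by an element of $A\odot D$,
we find isometries $v_l\in\cM$ and convex weights $t_l$ with
$\psi(\sum t_lv_lrv_l^*)<\gamma$.
By Kaplansky's theorem we can approximate $v_l$ $*$-strongly
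by contractions $v'_l\in D$.
The elements $\sqrt{t_l}\,v'_l$, together with $(1-\sum t_lv_l'^*v'_l)^{1/2}$,
then contradict the choice of $\psi$.
\end{proof}

\begin{prop}\label{modsmall}
Let $a\in B_+$ and $c\in\Cu(B_\omega)$ satisfy $2n[a]\leq nc$ for some $n$.
For any block $D$ and $\delta>0$, there is
a $G$-invariant positive contraction $r\in\cF\cap D'$ such that
$[((1-r)a-\delta)_+]\leq c$, and
$M[r]\leq[1]$ in $\Cu(\cF\cap D')$ for all $M\in\N$.
\end{prop}
\begin{proof}
We first prove an approximate version.
Suppose that $c\in B_+$ and $2n[a]\leq n[c]$.
Let $A_0\subset A$ and $K\subset G$ be finite, and let $M\in\N$ and $\ep>0$.
We claim that there are a positive contraction $r\in A$
and $V_1,\dots,V_M\in A$ of norm at most $2$ with the following properties.
\begin{enumerate}
\item $((1-r)^{1/2}a(1-r)^{1/2}-\delta)_+\precsim c$ in $B$.
\item $\lVert[r,x]\rVert<\ep$ and $\lVert\alpha_g(r)-r\rVert<\ep$
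for $x\in A_0$ and $g\in K$.
\item $\lVert[V_p,x]\rVert<\ep$ and
$\lVert V_p^*V_q-\delta_{p,q}r\rVert<\ep$ for $x\in A_0$ and $p,q\leq M$.
\end{enumerate}

Let $I$ be the kernel of $A\otimes_{\max}\cD\to A\otimes(\cD/J)$.
By Lemma \ref{quotient} and (E1), there is
$Y\in(A\otimes_{\max}\cD)\rtimes_rG$ such that
$a-Y^*cY$ is within $\delta/2$ of $I\rtimes_rG$.
Let $\gamma>0$ be small.
The ideal $I$ has a quasicentral, asymptotically invariant approximate unit
\cite[Lemma 1.4]{Kas}.
So some positive contraction $r\in I$ satisfies
\[
\lVert(1-r)^{1/2}(a-Y^*cY)(1-r)^{1/2}\rVert<\delta,\quad
\lVert[r^{1/2},x]\rVert<\gamma,\quad\lVert\alpha_g(r)-r\rVert<\gamma
\]
for $x\in A_0$ and $g\in K$.
Map $r$ to $\prod_\omega(A\otimes_{\max}D^{(m)})$, treat $Y$ likewise using (E3),
and lift them to sequences $(r_m)$ and $(Y_m)$ with $0\leq r_m\leq1$.
For most $m$ the three inequalities hold for $r_m$ and $Y_m$.
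Since $(\id\otimes\tau)(r)=0$ for every $\tau\in\cT$, for most $m$ we also have
$\lVert(\id\otimes\tau)(r_m)\rVert\leq\gamma^2/2$
for all extremal $\tau\in T(D^{(m)})$, and hence for all $\tau\in T(D^{(m)})$.
Fix such an $m$, and take $x_l\in D^{(m)}$ from Lemma \ref{dixmier}
with $\gamma^2$ in place of $\gamma$.
By repeating and rescaling them, we may assume $\lVert x_l\rVert<\gamma$.
The elements $y_l=x_lr_m^{1/2}$ satisfy
\[
\lVert y_l\rVert<\gamma,\qquad
\Bigl\lVert\sum y_l^*y_l-r_m\Bigr\rVert<\gamma,\qquad
\Bigl\lVert\sum y_ly_l^*\Bigr\rVert<\gamma^2.
\]
Moreover, for $x\in A_0$, both the row and the column with entries
$[y_l,x]=x_l[r_m^{1/2},x]$ have norm less than $2\gamma$.
Now map everything to $B_\omega$ and pass to a suitable coordinate.
We obtain $r\in A$ and $y_l\in A$ for which all these strict inequalities hold.
In particular (1) and (2) hold if $\gamma$ is small.

Let $u_{p,l}$ be distinct free generators of $C^*_r(\mathbb F_\infty)$
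and put $V_p=\sum_ly_l\otimes u_{p,l}$.
Apply Lemma \ref{free} to the row $(V_1,\dots,V_M)$
and to the commutators $[V_p,x\otimes1]$.
For small $\gamma$ we get (3) in $A\otimes C^*_r(\mathbb F_\infty)$,
together with $\lVert V_p\rVert<2$.
The algebra $C^*_r(\mathbb F_\infty)$ embeds unitally into $\cZ_\omega$,
because $\cZ$ is selfless \cite{Ro2}.
Since $A$ is exact and $\cZ$-stable, there are homomorphisms
\[
A\otimes\cZ_\omega\to(A\otimes\cZ)_\omega\to(A_\omega)_\omega
\]
whose composition sends $x\otimes1$ to $x$.
Passing to coordinates twice, we obtain $V_p\in A$. This proves the claim.

In the situation of the proposition, represent $c$ by a positive sequence $(c_j)$.
There is $\theta>0$ such that
$2n[(a-\delta/2)_+]\leq n[(c_j-\theta)_+]$ for most $j$.
For these $j$, apply the claim to $(a-\delta/2)_+$ and $(c_j-\theta)_+$,
with $\delta/2$ in place of $\delta$, $M=j$, $\ep=1/j$
and with $K$ increasing to $G$.
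For $A_0$ take the first $j$ terms of a dense sequence in $A$,
together with the $j$-th coordinates of lifts of
the first $j$ terms of a dense sequence in $D$.
The resulting sequences define elements $r$ and $V_p$ $(p\in\N)$ of $\cF\cap D'$
such that $r$ is $G$-invariant and $V_p^*V_q=\delta_{p,q}r$.
Hence $M[r]\leq[1]$ for all $M$.
Since $r$ commutes with $a$, property (1) gives $[((1-r)a-\delta)_+]\leq c$.
\end{proof}

\section{Pureness of crossed products}

We now combine the preceding sections.
The following lemma is the inductive step.
On the part of $a$ which Proposition \ref{modsmall} leaves untreated,
it places a twisted version of $\tilde a$ in a prescribed small reserve $f$.

\begin{lem}\label{step}
Let $a,\tilde a\in B_+$, $f\in\Cu(B)$ and $c\in\Cu(B_\omega)$.
Suppose that $2n[a]\leq nc$ and $[\tilde a]\leq Lf$ for some $n$ and $L$.
For any block $D$, $k\in\N$ and $\delta>0$,
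there is a contraction $v\in\cF\cap D'$ such that $r=v^*v$ is $G$-invariant and
\[
[((1-r)a-\delta)_+]\leq c,\qquad k[(v^*\tilde av-\delta)_+]\leq f
\]
in $\Cu(B_\omega)$.
\end{lem}
\begin{proof}
Take $r_0$ from Proposition \ref{modsmall} with $\delta/2$ in place of $\delta$.
Take $z$ and $y_1,\dots,y_M$ from Lemma \ref{place}, applied to $\tilde a$ and $f$.
Put $e=\sum y_ly_l^*$. Then $z^*ze=e$ and
$(M+1)[r_0]\leq[1]\leq M[e]$ in $\Cu(\cF\cap D')$.
By almost unperforation, $r_0\precsim e$.
Choose $\ep>0$ with $\ep\lVert a\rVert\leq\delta/2$, and choose
$v_0\in\cF\cap D'$ with $v_0^*v_0=(r_0-\ep)_+$ and $v_0v_0^*\in\her(e)$.
Let $v=zv_0$.
Then $r=v^*v=(r_0-\ep)_+$ is invariant and $\lVert r-r_0\rVert\leq\ep$,
which gives the first inequality.
The second holds because
$v^*\tilde av\leq\delta+v_0^*(z^*\tilde az-\delta)_+v_0$.
\end{proof}

\begin{thm}\label{comparison}
If $x,y\in\Cu(B)$ and $4nx\leq ny$ for some $n\in\N$, then $x\leq y$.
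\end{thm}
\begin{proof}
It suffices to show that $[(a-2\ep)_+]\leq y$
whenever $a\in B_+$, $[a]\ll x$ and $\ep>0$.
Take $N,C,K$ from Theorem \ref{recurrence} and define $\tilde a$ as before.
Put $k=(1+2\lvert K\rvert)^N$ and $\delta=\ep/(2NkC)$.

Choose $y'\ll y$ with $4n[a]\leq ny'$.
Proposition \ref{glimm} gives $f\ll f_0$ in $\Cu(B)$ such that
$10Nf_0\leq y$ and $y'$ is dominated by a multiple of $f$.
So $[a]\leq Lf$ for some $L$, and $[\tilde a]\leq\lvert K\rvert Lf$.
Lemma \ref{split} with $M=4$ gives $y_1\in\Cu(B)$ with
$2Nf+y_1\leq y$ and $4y\leq5y_1$.
With $n'=5n$, we then have $3n'[a]\leq n'y_1$.

We construct contractions $v_1,\dots,v_N$ in mutually commuting blocks.
They will be such that $r_j=v_j^*v_j$ is $G$-invariant and,
with $a_j=\sum_{i\leq j}(1-r_i)a$,
\begin{equation}\label{induction}
k[(v_j^*\tilde av_j-\delta)_+]\leq f,\qquad[(a_j-2j\delta)_+]\leq y_1+jf
\end{equation}
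in $\Cu(B_\omega)$.
We start with $a_0=0$. Suppose that $v_1,\dots,v_j$ have been chosen.
Since $0\leq a_j\leq ja$, we have $[a_j]\leq[a]$.
By (O5) there is $c\in\Cu(B_\omega)$ with
\[
[(a_j-(2j+1)\delta)_+]+c\leq y_1+jf\leq[a]+c.
\]
Thus $3n'[a]\leq n'[a]+n'c$.
Iterating this inequality $L$ times yields
\[
(2L+1)n'[a]\leq n'[a]+Ln'c\leq Ln'(f+c).
\]
So Lemma \ref{step} applies with $f+c$ in place of $c$.
It gives $v_{j+1}$ commuting with the block generated by $v_1,\dots,v_j$, and
\begin{align*}
[(a_{j+1}-(2j+2)\delta)_+]
&\leq[(a_j-(2j+1)\delta)_+]+[((1-r_{j+1})a-\delta)_+]\\
&\leq y_1+(j+1)f.
\end{align*}
This completes the construction.

Apply Theorem \ref{recurrence} to the columns $(v_j,(1-r_j)^{1/2})$.
There are at most $k$ words.
Suppose first that all factors of a word $w$ are of the form $(1-r_j)^{1/2}$.
Then $w$ commutes with $a$, and
\[
w^*aw\leq a_N\leq2N\delta+(a_N-2N\delta)_+.
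\]
Every other word is of the form $\alpha_g(v_j)w'$
with $g\in K$ and $\lVert w'\rVert\leq1$.
For such a word \eqref{word} gives $w^*aw\leq\delta+b_w$,
where $b_w\geq0$ and $b_w\precsim(v_j^*\tilde av_j-\delta)_+$.
Altogether,
\[
a\leq2\ep+Ck(a_N-2N\delta)_++C\sum_wb_w.
\]
By \eqref{induction} we conclude that
$[(a-2\ep)_+]\leq(y_1+Nf)+Nf\leq y$.
This holds in $\Cu(B_\omega)$, and therefore in $\Cu(B)$.
\end{proof}

\begin{thm}\label{main}
Let $G$ be a countable exact group and let $A$ be
a separable exact $\cZ$-stable $C^*$-algebra.
For every action, and more generally every cocycle action, of $G$ on $A$,
the reduced crossed product is pure.
\end{thm}
\begin{proof}
Pureness is invariant under stabilization.
By the Packer-Raeburn trick \cite{PR}, we may therefore assume that
$A$ is stable and that the action is genuine.

Suppose that $x<_sy_j$ for $j=0,\dots,3$.
Then there is $n$ with $nx\leq ny_j$ for all $j$,
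and Theorem \ref{comparison} gives $x\leq y_0+\dots+y_3$.
So $B=A\rtimes_rG$ has $3$-comparison.

As $B$ is exact, the functionals on $\Cu(B)$ are the rank functions $d_\tau$
of the lower semicontinuous traces $\tau:B_+\to[0,\infty]$ \cite{H,BK,ERS}.
If $d_\tau(x)\leq\gamma d_\tau(y)$ for some $\gamma<1$ and all $\tau$,
then $x'<_sy$ for every $x'\ll x$ (see \cite{ERS,Ro1}).
Theorem \ref{comparison} thus shows that
\begin{equation}\label{five}
5d_\tau(x)\leq d_\tau(y)\text{ for all }\tau\quad\Longrightarrow\quad x\leq y.
\end{equation}

For divisibility we approximate a trace function by a rank function
(compare H. Thiel's work on the simple case \cite{Th}).
Let $x'\ll x=[a]$ and $N\in\N$.
Choose a positive contraction $g\in C^*(a)$ with $[g]\ll x$
which acts as a unit on some $(a-\ep)_+$ with $x'\leq[(a-\ep)_+]$.
We may take $g=(g_1-1)_+$ for some $g_1\in C^*(a)_+$ with $[g_1]\ll x$.
Then $d_\tau(x')\leq\tau(g)\leq d_\tau(x)$.
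By Proposition \ref{glimm} there is $e\in B_+$ with
$10N[e]\leq x$ and $[g_1]\leq L[e]$.
Hence $g=\sum_{i=1}^Lz_i^*z_i$ with $z_iz_i^*\in\her(e)$.
Put
\[
h=\frac1{10N}\sum_iz_iz_i^*,\qquad y=\sum_{j=0}^\infty[(h-j)_+].
\]
The second sum is finite.
Since $\tau(h)=\int_0^\infty d_\tau((h-t)_+)\,dt$, we have
\[
\frac{\tau(g)}{10N}\leq d_\tau(y)\leq\frac{\tau(g)}{10N}+d_\tau(e)
\leq\frac{d_\tau(x)}{5N}.
\]
By \eqref{five}, $Ny\leq x$ and $x'\leq50Ny$.
So $B$ is $49$-almost divisible, and Theorem \ref{mnpure} finishes the proof.
\end{proof}

\begin{cor}
Let $B$ be a crossed product as in Theorem \ref{main}.
\begin{enumerate}
\item If $a,b\in(B\otimes\mathcal K)_+$ and
$d_\tau(a)\leq\gamma d_\tau(b)$ for some $\gamma<1$
and all lower semicontinuous traces $\tau$, then $a\precsim b$.
\item $B$ is purely infinite if and only if
its lower semicontinuous traces take only the values $0$ and $\infty$.
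\item Every simple quotient of an ideal of $B$
is purely infinite or has stable rank one.
\end{enumerate}
\end{cor}
\begin{proof}
(1) is almost unperforation, rewritten as in the proof above,
and (2) follows from (1).
For (3), note that pureness passes to ideals and quotients.
A separable simple pure $C^*$-algebra is purely infinite or stably finite,
and in the second case it has stable rank one by \cite{Lin}.
\end{proof}

\section{Non-exact groups}

In this section we show that Theorem \ref{main} fails for every non-exact group.
The idea is that ghost operators do not see
the fluctuations of the Bernoulli shift on $\cZ^{\otimes G}$.
Therefore a topological obstruction in a commutative coefficient algebra
survives tensoring with this shift.

\begin{thm}\label{nonexact}
Let $G$ be a countable group which is not exact.
There is an action of $G$ on
a unital separable nuclear $\cZ$-stable $C^*$-algebra $A$
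such that $\Cu(A\rtimes_rG)$ is not almost unperforated.
\end{thm}
\begin{proof}
Regard $\ell^\infty(G)\rtimes_rG$ as an algebra of operators on $\ell^2(G)$.
An element of it is called a ghost
if its matrix entries tend to zero at infinity on $G\times G$.
The ghosts form an ideal.
Since $G$ is not exact, it does not have property A \cite{Oz1},
and so there is a non-compact ghost \cite{RW}.
Hence there is a positive ghost $T$ of essential norm one.
As $G$ is not amenable, a paradoxical decomposition gives
isometries $s_1,s_2,s_3\in\ell^\infty(G)\rtimes_rG$ with orthogonal ranges.
The ghost $T'=\sum s_iTs_i^*$ satisfies $[T']=3[T]$.

Choose a separable unital invariant subalgebra $C_0\subset\ell^\infty(G)$
with $T,s_i\in C_0\rtimes_rG$, and put
\[
C=C_0\otimes C((S^2)^G),\qquad A=C\otimes\cZ^{\otimes G},
\]
where $G$ acts diagonally and shifts the coordinates.
Let $p\in M_2(C)$ be the Bott projection in the coordinate $1\in G$,
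and let $y_1,y_2$ be its columns.
Set
\[
b=p(1_2\otimes T')p=y_1T'y_1^*+y_2T'y_2^*.
\]
Since $y_1^*y_1+y_2^*y_2=1$, we have $3[T]=[T']\leq2[b]$.

Suppose that $\Cu(A\rtimes_rG)$ is almost unperforated.
Then $\lVert v^*bv-T\rVert<1/4$ for some $2\times1$ matrix $v$ over $A\rtimes_rG$.
We may assume that
\[
v=v_0+\sum_{i=1}^nw_iz_i,
\]
where $v_0$ and $w_i$ are matrices over the algebraic crossed product of $C$,
and each $z_i\in\cZ^{\otimes G}$ has trace zero
and involves finitely many coordinates.

Let $\tau$ be the trace of $\cZ^{\otimes G}$, with cyclic vector $\hat1$.
For $x\in(S^2)^G$, let $\pi_x$ be the regular representation on
$\ell^2(G)\otimes L^2(\cZ^{\otimes G},\tau)$ induced from
evaluation at $1$ on $C_0$, evaluation at $x$,
and the GNS representation of $\tau$.
Then $C\rtimes_rG$ acts on the first tensor factor only, and $\pi_x(T)=T$.
Choose finitely supported unit vectors $\xi_j\in\ell^2(G)$,
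whose supports eventually avoid every finite set,
such that $\langle T\xi_j,\xi_j\rangle\geq3/4$.
Then
\begin{equation}\label{lower}
\lVert\pi_x(b^{1/2}v)(\xi_j\otimes\hat1)\rVert^2\geq1/2
\quad\text{for all }x\text{ and }j.
\end{equation}

Let $S_x(s,t)$ be the matrix entries of $\pi_x(w_i^*bw_i)$.
They tend to zero at infinity uniformly in $x$, because $T'$ is a ghost.
We have
\[
\lVert\pi_x(b^{1/2}w_iz_i)(\xi_j\otimes\hat1)\rVert^2
=\sum_{s,t}\overline{\xi_j(s)}\,\xi_j(t)\,S_x(s,t)\,
\tau\bigl(\alpha_s^{-1}(z_i)^*\alpha_t^{-1}(z_i)\bigr).
\]
The last factor vanishes unless $st^{-1}$ lies in a fixed finite set.
Hence the sum tends to zero as $j\to\infty$, uniformly in $x$.
By \eqref{lower}, there is $j$ such that
$\pi_x(b^{1/2}v_0)\xi_j\neq0$ for all $x$.
Since $b=pbp$, also $\pi_x(pv_0)\xi_j\neq0$ for all $x$.

These vectors depend continuously on $x$
and are supported in a fixed finite set $W\subset G$.
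They form a nowhere vanishing section of $\bigoplus_{s\in W}L_{s^{-1}}$,
where $L_s$ is the Bott line bundle in the coordinate $s$.
Restrict this section to the product of the spheres indexed by $W^{-1}$.
There the Euler class of the bundle is the product of
the generators of the second cohomology groups of the spheres, which is not zero.
This is a contradiction.
\end{proof}

\begin{cor}
For a countable discrete group $G$, the following are equivalent.
\begin{enumerate}
\item $G$ is exact.
\item $A\rtimes_rG$ is pure for every action of $G$
on a separable exact $\cZ$-stable $C^*$-algebra $A$.
\item $A\rtimes_rG$ has strict comparison for every action of $G$
on a unital separable nuclear $\cZ$-stable $C^*$-algebra $A$.
\end{enumerate}
\end{cor}

\begin{rem}
The crossed products in Theorem \ref{nonexact} are not simple.
We do not know whether a non-exact group can produce a simple counterexample.
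Nor do we know whether exactness of $A$ can be dropped from Theorem \ref{main}.
It was used only in Proposition \ref{modsmall}
and to identify the functionals on $\Cu(B)$.
\end{rem}

\end{document}
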